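# No splash for two-fluid Euler interfaces in three and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fefferman–Ionescu–Lie and Coutand–Shkoller proved that a locally smooth interface between two irrotational ideal fluids in the plane cannot touch itself in finite time. We prove this in three dimensions, and in every dimension. We also exclude contact with a rigid wall, and we allow vorticity in both fluids. No bound on the vorticity is assumed for planar flows or for axisymmetric flows without swirl in a container. For general three-dimensional flows, a condition weaker than that of Beale–Kato–Majda suffices. In the setting of Fefferman–Ionescu–Lie, we improve their double exponential lower bound on the separation to a single exponential. The proof combines the closest-point method of Gancedo and Strain with a one-sided Lipschitz estimate for the tangential velocity.

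## 1. Introduction

### 1.1. Previous results

A *splash* occurs when a fluid interface touches itself in finite time while remaining locally smooth. For one ideal fluid bounded by vacuum, splashes do occur. They were constructed by Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [4] in two dimensions, and by Coutand and Shkoller [8] in three.

Gancedo and Strain [11] excluded splashes for the Muskat problem and for SQG fronts. They differentiate the minimal distance between two branches of the interface, and use the cancellation that comes from the tangents being parallel at the closest points.

For two ideal fluids of positive density, the best known results are planar and irrotational.

* Fefferman, Ionescu and Lie [10] exclude splashes of periodic curves. They assume space-time bounds in $C^4$ for a regular parametrization and in $C^3$ for the trace of one velocity. Their lower bound on the separation is $\exp(-Ce^{Ct})$.
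* Coutand and Shkoller [9] exclude splashes in a planar container, assuming $W^{2,\infty}$ bounds for the curvature and for the trace of one velocity. They also assume that the interface stays away from the wall.

Bulut [2] and Hao [13] treat planar systems in which one fluid is viscous, respectively viscous and conducting. The inviscid fluid is irrotational in both works. Coutand [7], also in the plane, allows vorticity and shows that contact forces blow-up of the curvature or of $\int\|\nabla u^-\|_{L^\infty}dt$, where $u^-$ is the velocity of the outer fluid.

To my knowledge, whether a second ideal fluid prevents the three-dimensional splash of [8] has remained open, even for irrotational flows. We show that it does.

### 1.2. Setting

Let $n\ge2$. Let $\mathcal D\subset\mathbb T^k\times\mathbb R^{n-k}$, $0\le k\le n$, be a domain whose boundary, the *wall*, is smooth, compact and possibly empty. The interface $\Gamma(t)\subset\mathcal D$ is a compact embedded hypersurface without boundary, not necessarily connected. It separates $\mathcal D$ into open sets $\Omega^\pm(t)$, one on each side.

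Let $\nu$ be the unit normal pointing out of $\Omega^+$. Let $V$ be the normal speed, $\mathrm{II}$ the second fundamental form, and $H=\operatorname{div}_\Gamma\nu$. The equations are

$$
\begin{aligned}
&\partial_tu^\pm+u^\pm\cdot\nabla u^\pm=-\nabla(p^\pm/\rho^\pm+U),\qquad \operatorname{div}u^\pm=0&&\text{in }\Omega^\pm(t),\\
&V=u^+\cdot\nu=u^-\cdot\nu,\qquad p^+-p^-=\sigma H&&\text{on }\Gamma(t),
\end{aligned}\tag{1}
$$

with the velocity tangent to the wall. Here $\rho^\pm>0$ and $\sigma\ge0$ are constants. The potential $U(x)$ is smooth with bounded first and second derivatives, which includes gravity.

A *classical solution* on $[0,T)$ is one for which $\Gamma(t)=X(t,M)$, where $X$ is a $C^4$ family of embeddings of a compact manifold $M$, and $u^\pm,p^\pm$ are $C^3$ in $(t,x)$ up to the boundary. No uniformity as $t\to T$ is implied. For local existence in three dimensions with $\sigma>0$, see [1, 5].

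For a function $F$ on $\Gamma(t)$, write $|F|_2=|F|+|\nabla F|+|\nabla^2F|$. This is a pointwise quantity, and the derivatives are covariant derivatives on $\Gamma(t)$, applied to each Cartesian component. Local smoothness means that, for some $K\ge1$, at every point of every $\Gamma(t)$,

$$|\mathrm{II}|+|\nabla\mathrm{II}|+\sigma|\nabla^2H|\le K,\tag{H1}$$

$$\min\{|u^+|_2,\ |u^-|_2\}\le K.\tag{H2}$$

For $n=2$, these bounds follow from those assumed in either [9] or [10]. In (H2), the fluid that is regular may change from point to point. We enlarge $K$ so that the wall also satisfies $|\mathrm{II}|+|\nabla\mathrm{II}|\le K$.

**Separation.** Put $\Sigma(t)=\Gamma(t)\cup\partial\mathcal D$. Let $\operatorname{dist}_\Sigma$ be its intrinsic distance, which is infinite between different components. Fix $\ell\in(0,1/(2K)]$, smaller than a tenth of every period of the torus. A geodesic of $\Sigma$ of length $s\le2\ell$ has chord at least $s-Ks^2/2\ge s/2$. Thus

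$$|x-x'|\ge\tfrac12\operatorname{dist}_\Sigma(x,x')\quad\text{if }\operatorname{dist}_\Sigma(x,x')\le2\ell.\tag{2}$$

Define

$$\delta(t)=\min\{|x-x'|:\ x,x'\in\Sigma(t),\ \operatorname{dist}_\Sigma(x,x')\ge\ell\}>0 .$$

Then $|x-x'|\ge\min\{\delta(t),\frac12\operatorname{dist}_\Sigma(x,x')\}$ for all $x,x'\in\Sigma(t)$. A positive lower bound for $\delta$ therefore excludes self-contact at a point or along any larger set. It also excludes collisions between components and contact with the wall.

**Vorticity.** Let $\omega_{ij}^\pm=\partial_iu_j^\pm-\partial_ju_i^\pm$. We use Hilbert–Schmidt norms for tensors, and set

$$\mu(t)=\max_\pm\max_{\Gamma(t)}\big|\,\omega^\pm|_{T\Gamma\times T\Gamma}\big|,$$

$$N(t)=\max_\pm\sup_{x\in\Gamma(t)}\Big(\|\omega^\pm\|_{L^{n+1}(\Omega^\pm\cap B(x,1))}+\|u^\pm\|_{L^2(\Omega^\pm\cap B(x,1))}\Big).$$

For $n=2$ we have $\mu=0$. For $n=3$ we have $\mu=\sqrt2\max|\nu\cdot\operatorname{curl}u^\pm|$.

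### 1.3. Results

Unless stated otherwise, $c,C>0$ depend only on $K$, $\ell$, the fixed data $n,\mathcal D,\rho^\pm,\sigma,U$, and the initial data. They do not depend on $T$.

**Theorem 1.** *Let a classical solution on $[0,T)$ satisfy (H1) and (H2). If $T<\infty$ and $\int_0^T(\mu+N)\,dt<\infty$, then $\inf_{t<T}\delta(t)>0$.*

*Moreover, for any $T\le\infty$, if $\int_0^T\mu\,dt\le\frac14$, then*

$$\delta(t)\ge c\exp\Big(-Ce^{Ct}-C\int_0^tN(s)\,ds\Big),\qquad 0\le t<T.\tag{3}$$

In the main cases, the condition on $\mu+N$ holds automatically.

**Theorem 2.** *Let a classical solution satisfy (H1) and (H2). Then $\delta(t)\ge c\exp(-Ce^{Ct})$ in each of the following cases.*

* *(a) $n\ge2$, $\overline{\mathcal D}$ is compact, and the initial velocities are irrotational.*
* *(b) $n\ge2$, there is no wall, and $u^\pm(t)$ are irrotational and square integrable for each $t$.*
* *(c) $n=2$, $\overline{\mathcal D}$ is compact, and the vorticity is arbitrary.*
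* *(d) $\mathcal D\subset\mathbb R^3$ is bounded, and the solution is axisymmetric without swirl.*

*For a general flow with $n=3$, $\overline{\mathcal D}$ compact and $T<\infty$, we have $\inf_{t<T}\delta(t)>0$ provided that, for both signs,*

$$\int_0^T\Big(\|\operatorname{curl}u^\pm\|_{L^4(\Omega^\pm)}+\|\nu\cdot\operatorname{curl}u^\pm\|_{L^\infty(\Gamma)}\Big)dt<\infty.\tag{4}$$

*The second term vanishes for all time if it vanishes initially.*

Cases (a) and (b) with $n=3$ are the three-dimensional no-splash theorem. Condition (4) is weaker than the Beale–Kato–Majda condition $\operatorname{curl}u^\pm\in L^1_tL^\infty_x$.

For contact between two sheets in an irrotational flow, no hypothesis on either velocity trace is needed.

**Theorem 3.** *Consider a classical solution on $[0,T)$, $T<\infty$, in setting (a), or in setting (b) with bounded kinetic energy. Do not assume (H1) or (H2). Suppose that $X$ extends to a $C^\infty$ map on $[0,T]\times M$ and that $X(T,\cdot)$ is an immersion. Suppose that no point lies on three or more sheets at time $T$, with the wall counted as a sheet. Then $X(T,\cdot)$ is an embedding into $\mathcal D$.*

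Finally, we improve the rate.

**Theorem 4.** *In case (a), (b) or (c), assume (H1), and assume that $|u^+|_2\le K$ everywhere on $\Gamma(t)$. Assume that each component of $\Gamma(t)$ has intrinsic diameter at most $K$. If $n\ge3$, assume also that the tangential parts of $u^\pm(0)$ are gradients on $\Gamma(0)$; this is automatic for simply connected components. Then*

$$\sup_{t<T}\max_{\Gamma(t)}|u^\pm|\le C,\qquad \delta(t)\ge ce^{-Ct}.$$

The bounds assumed in [10] imply those of Theorem 4. As in [9, 10], none of these results excludes contact accompanied by a loss of local regularity.

### 1.4. The method

Following [11], we differentiate $\delta$ at a closest pair of points. The tangent planes there are parallel, so the gap has thickness $h\approx\delta$ over a disc of radius $r\approx\sqrt\delta$. We measure the flux out of this region, in the spirit of Córdoba and Fefferman [6]. With only a bound on the velocity, this gives $\delta'\gtrsim-\sqrt\delta$, which permits contact.

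The new observation is that a *one-sided* bound on the tangential strain, on just one of the two sheets, gives $\delta'\gtrsim-\delta$. Here we use the second-order condition at the minimum. The Hessian of $h$ is nonnegative, and this is the sign needed to pair it with a one-sided bound. This is done in Section 2.

Section 3 derives the one-sided bound from the equations. As in [10], we eliminate the pressure by a density-weighted difference of the velocities. The gradient of this difference satisfies a matrix Riccati equation, whose scalar version appears in [9]. Compression may blow up, but expansion stays controlled. This is the mechanism of Oleinik's inequality and of semiconcavity for Hamilton–Jacobi equations [3]. Normal vorticity produces a term of the wrong sign, which we remove with a corrector.

## 2. An estimate in a thin gap

This section is purely kinematic. Put $m=n-1$, and write $x=(y,z)\in\mathbb R^m\times\mathbb R$ and $u=(u',u_n)$. Let $B_r\subset\mathbb R^m$ be the ball of radius $r$ about $0$.

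**Lemma 5.** *For each $K_1\ge1$ there are $\delta_1\in(0,1)$ and $C$, depending only on $n$ and $K_1$, with the following property.*

*Let $0<\delta\le\delta_1$ and $r=\sqrt{\delta/(2K_1)}$. Let $f_0,f_1$ have $C^3(\overline{B_r})$ norms at most $K_1$, and put $h=f_1-f_0$. Suppose that*

$$f_0(0)=0,\quad f_1(0)=\delta,\quad\nabla f_0(0)=\nabla f_1(0)=0,\quad P:=\nabla^2h(0)\ge0 .$$

*Let $Q=\{(y,z):y\in B_r,\ f_0(y)<z<f_1(y)\}$. Let $u\in C^2(\overline Q)$ be divergence free, with vorticity $\omega$. Define*

$$a_j(y)=(u_n-u'\cdot\nabla f_j)(y,f_j(y)),\qquad \zeta(y)=(u'+u_n\nabla f_0)(y,f_0(y)).$$

*Suppose that $\|a_j\|_{C^2(\overline{B_r})}\le K_1$ for $j=0,1$. Suppose also that, for some $\Lambda\ge1$,*

$$|u(y,f_0(y))|\le\Lambda,\qquad \tau_i\tau_j\,\partial_i\zeta_j(y)\le\Lambda|\tau|^2\qquad(y\in B_r,\ \tau\in\mathbb R^m).\tag{5}$$

*Then*

$$a_1(0)-a_0(0)\ge-CS\delta,\qquad\text{where } S=\Lambda+\|\omega\|_{L^{n+1}(Q)}+\|u\|_{L^2(Q)}.$$

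**Proof.** Constants in this proof depend only on $n$ and $K_1$. By Taylor's formula, on $B_r$,

$$\delta/2\le h\le3\delta/2,\qquad|\nabla f_j|\le K_1r .$$

In particular, $|Q|\le C\delta r^m\le Cr^{n+1}$. Let $Q'=Q\cap\{|y|<r/2\}$.

*Step 1. The mean velocity in the gap is bounded.* We claim that

$$\int_{Q'}|u|\le CS\,\delta r^m.\tag{6}$$

Choose $\eta\in C_c^\infty(B_r)$ with $0\le\eta\le1$, $\eta=1$ on $B_{r/2}$, and $|\nabla\eta|\le C/r$. Put

$$\chi=\eta^n,\qquad v=\chi(y)u,\qquad v^{(j)}(y)=v(y,f_j(y)).$$

We use the classical div–curl identity (compare [12, §3.1]):

$$|\nabla v|^2=\tfrac12|\nabla v-\nabla v^T|^2+(\operatorname{div}v)^2+\operatorname{div}\big((v\cdot\nabla)v-v\operatorname{div}v\big).\tag{7}$$

To compute the boundary term on the graph of $f=f_j$, write $\bar v=v^{(j)}$, $\mathbf n=(-\nabla f,1)$ and $b=\mathbf n\cdot\bar v=\chi a_j$. On the graph,

$$(v\cdot\nabla)v=(\bar v'\cdot\nabla_y)\bar v+b\,\partial_zv,\qquad\operatorname{div}v=\operatorname{div}_y\bar v'+\mathbf n\cdot\partial_zv .$$

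It follows that

$$\mathbf n\cdot\big((v\cdot\nabla)v-v\operatorname{div}v\big)=\bar v'\cdot\nabla b+\nabla^2f(\bar v',\bar v')-b\operatorname{div}_y\bar v'.$$

The integral of this expression in $y$ equals $\int\big(2\bar v'\cdot\nabla b+\nabla^2f(\bar v',\bar v')\big)dy$. Since $|\nabla b|\le C/r$, its absolute value is at most $C\int|\bar v|^2dy+Cr^{m-2}$.

Let $J=\int_Q|\nabla v|^2$. There is no lateral boundary term, so integrating (7) gives

$$J\le C\int_Q\big(|\omega|^2+|\nabla\chi|^2|u|^2\big)+C\int_{B_r}\big(|v^{(0)}|^2+|v^{(1)}|^2\big)+Cr^{m-2}.\tag{8}$$

Integrating upward from the lower graph and using (5), we get

$$|v(y,z)|^2\le2\Lambda^2+3\delta\int_{f_0(y)}^{f_1(y)}|\partial_zv(y,s)|^2ds,\qquad f_0(y)\le z\le f_1(y).\tag{9}$$

So the boundary integrals in (8) are at most $C\Lambda^2r^m+C\delta J$. If $\delta_1$ is small, the term $C\delta J$ can be absorbed on the left of (8). Now integrate (9) over $Q$, and use $\delta^2r^{m-2}\le C\delta r^m$:

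$$\int_Q\chi^2|u|^2\le C\Lambda^2\delta r^m+C\delta^2J\le C\Lambda^2\delta r^m+C\delta^2\int_Q|\omega|^2+C\delta^2\int_Q|\nabla\chi|^2|u|^2.$$

Hölder's inequality gives $\int_Q|\omega|^2\le Cr^m\|\omega\|_{L^{n+1}}^2$. Young's inequality gives

$$C\delta^2|\nabla\chi|^2\le C'\delta\,\eta^{2n-2}\le\tfrac12\chi^2+C''\delta^n.$$

Since $\delta^n\le C\delta r^m$, we obtain $\int_Q\chi^2|u|^2\le CS^2\delta r^m$. The Cauchy–Schwarz inequality now gives (6).

*Step 2. The flux identity.* Let $\varphi(y)=r^{-m}\varphi_0(y/r)$, where $\varphi_0\in C_c^\infty(B_{1/2})$ is a fixed nonnegative radial function of integral one. The first moments of $\varphi$ vanish. Taylor's formula and the divergence theorem give

$$a_1(0)-a_0(0)\ge\int(a_1-a_0)\varphi\,dy-Cr^2=\int_Qu'\cdot\nabla\varphi-Cr^2.\tag{10}$$

Define

$$W(y,z)=\int_{f_0(y)}^zu_n(y,s)\,ds,\qquad R_i(y,z)=\int_{f_0(y)}^z\omega_{ni}(y,s)\,ds\quad(1\le i\le m).$$

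Differentiating $W$ shows that $u'=\zeta+\nabla_yW+R$. Hence the last integral in (10) equals $I_1+I_2+I_3$, where

$$I_1=\int h\,\zeta\cdot\nabla\varphi\,dy,\qquad I_2=\int_Q\nabla_yW\cdot\nabla\varphi,\qquad I_3=\int_QR\cdot\nabla\varphi.$$

*Step 3. The main term.* Let $q(y)=\delta+\frac12y\cdot Py$. On $B_r$ we have $0\le q\le C\delta$, $|h-q|\le Cr^3$ and $|\zeta|\le C\Lambda$. Also $\int|\nabla\varphi|\le C/r$. Replacing $h$ by $q$ and integrating by parts, we find

$$I_1\ge-\int\varphi\,q\operatorname{div}\zeta\,dy-\int\varphi\,\zeta\cdot Py\,dy-C\Lambda r^2.$$

By (5), $\operatorname{div}\zeta\le m\Lambda$. So the first term is at least $-C\Lambda\delta$.

For the second term, write $\varphi(y)=\tilde\varphi(|y|)$ and put $\Phi(y)=\int_{|y|}^\infty s\tilde\varphi(s)\,ds$. Then $\Phi\ge0$ is supported in $B_{r/2}$, $\nabla\Phi=-y\varphi$, and $\int\Phi\le Cr^2$. Since $P\ge0$, diagonalizing $P$ and using (5) gives $P_{ij}\partial_j\zeta_i\le\Lambda\operatorname{tr}P$. Therefore

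$$-\int\varphi\,\zeta\cdot Py\,dy=\int\zeta\cdot P\nabla\Phi\,dy=-\int\Phi\,P_{ij}\partial_j\zeta_i\,dy\ge-C\Lambda r^2.$$

Thus $I_1\ge-C\Lambda\delta$.

*Step 4. The error terms.* Since $W$ vanishes on the lower graph,

$$I_2=-\int_QW\Delta\varphi-\int W(y,f_1(y))\,\nabla f_1\cdot\nabla\varphi\,dy .$$

We have $|W|\le\int_{f_0}^{f_1}|u|\,dz$ and $h|\Delta\varphi|+|\nabla f_1||\nabla\varphi|\le Cr^{-m}$. By (6),

$$|I_2|\le Cr^{-m}\int_{Q'}|u|\le CS\delta.$$

Finally,

$$|I_3|\le C\delta r^{-n}\int_Q|\omega|\le C\delta r^{-n}|Q|^{n/(n+1)}\|\omega\|_{L^{n+1}}\le CS\delta.$$

Inserting the three bounds in (10) proves the lemma. ∎

## 3. A one-sided bound on the interface

Let $\beta^\pm$ be the one-form on $\Gamma(t)$ given by $\beta^\pm(\tau)=u^\pm\cdot\tau$. Put

$$L(t)=1+\max_\pm\ \sup_{s\le t}\ \max_{\Gamma(s)}|u^\pm|.$$

**Proposition 6.** *Assume (H1), (H2) and $\int_0^T\mu\le\frac14$. Then $L(t)\le Ce^{Ct}$, and for both signs and all unit tangent vectors $\tau$,*

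$$\nabla\beta^\pm(\tau,\tau)\le CL(t)+\mu(t).\tag{11}$$

*If $n=2$, the right side can be replaced by $C\sqrt{L(t)}$.*

**Proof.** Fix a sign. Let $u$ be the velocity of that fluid and $v$ the velocity of the other. Write $p_u,p_v,\rho_u,\rho_v$ accordingly, and put $\kappa=\rho_v/\rho_u$.

*Step 1. Eliminating the pressure.* Parametrize the interface by the flow of $v$. Thus $Z(t,\cdot):M\to\Gamma(t)$ solves $\partial_tZ=v(t,Z)$ with $Z(0,\cdot)=X(0,\cdot)$. This is a $C^3$ family of diffeomorphisms, and we use it to regard all traces as functions on $M$. Let $g(t)$ be the induced metric and $\nabla$ its Levi-Civita connection. Define

$$\alpha_i=v\cdot\partial_iZ,\qquad\beta_i=u\cdot\partial_iZ,\qquad w_i=\beta_i-\alpha_i,\qquad D_t=\partial_t+w^j\nabla_j .$$

The normal velocities agree, so $u-v=w^j\partial_jZ$. Hence $D_t$ acts on functions as the material derivative of the fluid with velocity $u$.

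The Euler equation for $v$ gives

$$\partial_t\alpha_i=\partial_i\big(\tfrac12|v|^2-p_v/\rho_v-U\big).\tag{12}$$

The Euler equation for $u$ gives

$$D_t\beta_i=-\partial_i(p_u/\rho_u+U)+u\cdot\big(\partial_iv+w^j\nabla_j\nabla_iZ\big).$$

The vector $\nabla_j\nabla_iZ$ is normal, so its products with $u$ and with $v$ are equal. Also $\nabla_i\alpha_j=\partial_iv\cdot\partial_jZ+v\cdot\nabla_i\nabla_jZ$. Therefore

$$D_t\beta_i=\partial_i\big(\tfrac12|v|^2-p_u/\rho_u-U\big)+w^j\nabla_i\alpha_j.\tag{13}$$

Let $\xi=\beta-\kappa\alpha$, so that $w_i=\xi_i+(\kappa-1)\alpha_i$. By (12) and (13),

$$D_t\xi_i=\partial_i\Pi+B_{ij}w^j,\tag{14}$$

where

$$\Pi=(1-\kappa)\big(\tfrac12|v|^2-U\big)-\frac{p_u-p_v}{\rho_u},\qquad B_{ij}=\nabla_i\alpha_j-\kappa\nabla_j\alpha_i.$$

The pressures now appear only through $p_u-p_v=\pm\sigma H$.

Adding $\beta_j\nabla_iw^j$ to both sides of (13) gives Kelvin's theorem, with $\mathcal L_w$ the Lie derivative:

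$$(\partial_t+\mathcal L_w)\beta=d\big(\tfrac12|u|^2-p_u/\rho_u-U\big),\qquad(\partial_t+\mathcal L_w)\,d\beta=0.\tag{15}$$

Here $d\beta$ is the restriction of the vorticity of $u$ to the interface. Identities (12)–(15) hold for every classical solution.

*Step 2. Reduction to one trajectory.* Call a point of $[0,T)\times M$ *good* if $|v|_2\le K$ there. The set of good points is closed. Let $\dot g_{ij}=\partial_tg_{ij}=\partial_iv\cdot\partial_jZ+\partial_jv\cdot\partial_iZ$. At a good point, (H1) and the Gauss equation give

$$|\alpha|+|\nabla\alpha|+|\nabla^2\alpha|+|\dot g|+|\nabla\dot g|+|\nabla\Pi|+|\nabla^2\Pi|+|\mathrm{Rm}|\le C,\tag{16}$$

where $\mathrm{Rm}$ is the curvature tensor of $g$. The time derivative of the connection is the tensor

$$E^l_{ki}=\tfrac12g^{lj}(\nabla_k\dot g_{ij}+\nabla_i\dot g_{kj}-\nabla_j\dot g_{ki}),$$

so it too is bounded at good points.

Fix a time $t$ and a point of $M$. Let $\gamma:[0,t]\to M$ be the integral curve of $w$ ending at that point. Let $t_0$ be the last time in $[0,t]$ at which $|u|_2\le K$ on this curve, and put $t_0=0$ if there is no such time. In either case,

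$$|u|+|\nabla\beta|\le C\quad\text{at }(t_0,\gamma(t_0)),$$

where in the second case we use the initial data.

If $t_0=t$, the desired bounds hold at the chosen point. Otherwise, (H2) and closedness show that $(s,\gamma(s))$ is good for every $s\in[t_0,t]$. In particular, $|\xi|+|\nabla\xi|\le C$ at time $t_0$. From now on we work along this part of the curve.

Transport an orthonormal frame along $\gamma$ by $D_te_a=-\frac12g^{-1}\dot g\,e_a$. It remains orthonormal for $g(s)$. We identify tensors with their components in this frame, and write a prime for $d/ds$.

By (14) and (16), $|\xi'|\le C(1+|\xi|)$. Gronwall's inequality gives $|\xi|\le Ce^{Ct}$. Since $|u|\le C+|\xi|$, and since the time, point and sign were arbitrary, we obtain $L(t)\le Ce^{Ct}$.

Below we write $L=L(t)$. Note that $|\xi|+|w|\le CL$ along the curve.

*Step 3. The Riccati equation.* Put $A_{ki}=\nabla_k\xi_i$. Commuting derivatives in (14) gives

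$$D_tA_{ki}=\nabla_k\big(\partial_i\Pi+B_{ij}w^j\big)-(\nabla_kw^j)A_{ji}-E^l_{ki}\xi_l+(\mathrm{Rm}*w*\xi)_{ki}.$$

The last term is a contraction of the three indicated tensors. Since $\nabla w=A+(\kappa-1)\nabla\alpha$, in the moving frame this becomes

$$A'=-A^2+F_1A+AF_2+F_3,\qquad|F_1|+|F_2|\le C,\quad|F_3|\le CL^2.\tag{17}$$

Explicitly, $F_1=(1-\kappa)\nabla\alpha-\frac12\dot g$ and $F_2=B^T-\frac12\dot g$. If $n=2$, then $\mathrm{Rm}=0$, and so $|F_3|\le CL$.

Let $\lambda$ be the largest eigenvalue of the symmetric part of $A$, and let $A^{\rm a}$ be the antisymmetric part of $A$. Let $\Theta$ be the antisymmetric part of $\nabla\beta$, and put $\vartheta=|\Theta|$. Then

$$\vartheta\le\mu,\qquad|A^{\rm a}|\le\vartheta+C.$$

The function $\lambda$ is Lipschitz on $[t_0,t]$. At almost every time, $\lambda'=e\cdot A'e$, where $e$ is a unit eigenvector of the symmetric part for $\lambda$. We have

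$$Ae=\lambda e+A^{\rm a}e,\qquad A^Te=\lambda e-A^{\rm a}e .$$

It follows that

$$e\cdot A^2e=\lambda^2-|A^{\rm a}e|^2,\qquad|e\cdot(F_1A+AF_2)e|\le C(|\lambda|+|A^{\rm a}|).$$

The other eigenvalues, which may be very negative, do not appear. By (17),

$$\lambda'\le-\lambda^2+C|\lambda|+2\vartheta^2+CL^2.\tag{18}$$

*Step 4. The corrector.* We control only $\int\vartheta$, so the term $\vartheta^2$ in (18) must be removed. In the moving frame, the second identity in (15) reads

$$\Theta'=-G\Theta-\Theta G^T,\qquad G=\nabla w+\tfrac12\dot g,\qquad |G-A|\le C.$$

This equation is linear, so $\Theta$ vanishes either identically or nowhere on $[t_0,t]$. Moreover,

$$\tfrac12(\vartheta^2)'=-2\operatorname{tr}(\Theta^TG\Theta)\ge-2(\lambda+C)\vartheta^2.$$

In both cases $\vartheta'\ge-2(\lambda+C)\vartheta$. Define

$$\theta(s)=4\int_{t_0}^s\vartheta\in[0,1],\qquad Y=\lambda-\theta\vartheta.$$

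Using (18) and $|\lambda|\le|Y|+\vartheta$, we find that almost everywhere

$$
\begin{aligned}
Y'&\le-\lambda^2+2\theta\vartheta\lambda-2\vartheta^2+C|\lambda|+C\vartheta+CL^2\\
&\le-Y^2-\vartheta^2+C|Y|+C\vartheta+CL^2\\
&\le-\tfrac12Y^2+CL^2.
\end{aligned}
$$

Since $Y(t_0)\le C$, it follows that $Y(t)\le CL$. Hence $\lambda(t)\le CL+\mu(t)$. As $\nabla\beta=A+\kappa\nabla\alpha$, this proves (11).

If $n=2$, then $\vartheta=0$ and $L^2$ may be replaced by $L$ throughout. This gives the bound $C\sqrt L$. ∎

## 4. Proof of Theorem 1

We use a standard consequence of $|\mathrm{II}|+|\nabla\mathrm{II}|\le K$. There is a uniform $r_0>0$ such that each $x\in\Sigma(t)$ has an open neighborhood in $\Sigma(t)$ that is a graph over the ball of radius $r_0$ in $T_x\Sigma(t)$, with uniformly bounded $C^3$ norm. Indeed, a graph satisfies $|\nabla^2f|\le(1+|\nabla f|^2)^{3/2}|\mathrm{II}|$, so it continues with slope at most one to radius $c/K$. The bound on $\nabla\mathrm{II}$ then controls $\nabla^3f$. This fact does not depend on the distance to other sheets.

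By (H1), (H2) and $V=u^\pm\cdot\nu$, we also have

$$|V|_2\le C\quad\text{on }\Gamma(t).\tag{19}$$

Fix a small constant $\delta_0\le\ell/2$, and put $\bar\delta=\min\{\delta,\delta_0\}$. We take $\delta_0$ smaller than the minimum of $|x-x'|$ over pairs of wall points with $\operatorname{dist}_\Sigma(x,x')\ge\ell$. The further smallness conditions below depend only on $K$ and the fixed data.

*Step 1. The function $\bar\delta$ is locally Lipschitz.* Extend $X$ by the identity on the wall. Fix $t_*$, and let $\mathcal P$ be the compact set of parameter pairs whose intrinsic distance at time $t_*$ is at least $3\ell/2$.

For $t$ near $t_*$, pairs in $\mathcal P$ have intrinsic distance at least $\ell$, and all other pairs have intrinsic distance at most $2\ell$. By (2),

$$\bar\delta(t)=\min\Big\{\delta_0,\ \min_{(a,b)\in\mathcal P}|X(t,a)-X(t,b)|\Big\}$$

for $t$ near $t_*$. This proves the claim.

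*Step 2. Geometry at a closest pair.* Suppose that $\delta=\delta(t)<\delta_0$, and let $x_0,x_1$ realize the minimum. At least one of them lies on $\Gamma(t)$, say $x_0$. By (2), $\operatorname{dist}_\Sigma(x_0,x_1)>2\ell$. So the pair is an unconstrained local minimum of $|x-x'|$ on $\Sigma\times\Sigma$, and $x_1-x_0$ is normal to both sheets.

Choose Euclidean coordinates with $x_0=0$ and $x_1=\delta e_n$. The two sheets are graphs of functions $f_0,f_1$ over $B_{r_0}$, with $\nabla f_j(0)=0$. The difference $f_1-f_0$ has a local minimum at $0$, so its Hessian there is nonnegative.

Let $a_j$ be the upward normal speed of the $j$-th sheet multiplied by $\sqrt{1+|\nabla f_j|^2}$. It is zero if the sheet belongs to the wall. By (19), there is a uniform $K_1$ bounding $\|f_j\|_{C^3}$ and $\|a_j\|_{C^2}$.

Define $r$ and $Q$ as in Lemma 5. We take $\delta_0\le\delta_1$ so small that $r+2\delta<r_0$ and that $Q$ lies in a Euclidean chart contained in $B(x_0,1)$.

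We claim that $Q\cap\Sigma(t)=\emptyset$. Suppose that $x'=(y,z)$ belongs to this intersection. Since $f_1-f_0\le3\delta/2$, one of the two points $x=(y,f_j(y))$ satisfies $|x-x'|\le3\delta/4$. The definition of $\delta$ forces $\operatorname{dist}_\Sigma(x,x')<\ell$. Then (2) gives $\operatorname{dist}_\Sigma(x,x')\le3\delta/2$.

A path in $\Sigma$ that starts at $x$ and leaves the graph of $f_j$ has length at least $r_0-r>2\delta$. So $x'$ lies on that graph. This contradicts $x'\in Q$ and proves the claim.

The set $Q$ is connected and adjacent to $\Gamma(t)$, so it is filled by a single fluid. Let $u$ be its velocity. By the kinematic boundary conditions, the functions $a_j$ are those of Lemma 5.

*Step 3. The differential inequality.* Assume first that $\int_0^T\mu\le\frac14$. The functions $\zeta_i$ of Lemma 5 are the components, in the coordinates $y$, of the form $\beta^\pm$ of this fluid on the lower graph. In these coordinates the metric and the Christoffel symbols are uniformly bounded. Proposition 6 therefore gives (5) with $\Lambda=C(L(t)+\mu(t))$.

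Suppose that $t>0$ and that $\bar\delta$ is differentiable at $t$. Write $x_j=X(t,b_j)$. The function

$$s\mapsto|X(s,b_1)-X(s,b_0)|-\bar\delta(s)$$

is nonnegative near $t$ and vanishes at $t$. Since $e_n$ is normal to both sheets at the closest points, Lemma 5 gives

$$\bar\delta'(t)=e_n\cdot\big(\partial_tX(t,b_1)-\partial_tX(t,b_0)\big)=a_1(0)-a_0(0)\ge-C(L+\mu+N)\,\bar\delta(t).$$

At a point of differentiability where $\bar\delta=\delta_0$, the derivative is zero. So the differential inequality holds almost everywhere, and

$$\bar\delta(t)\ge\bar\delta(0)\exp\Big(-C\int_0^t(L+\mu+N)\,ds\Big).\tag{20}$$

Together with $L(t)\le Ce^{Ct}$, this proves (3).

For the first assertion of the theorem, choose $t_1<T$ with $\int_{t_1}^T\mu\le\frac14$, and apply (3) with $t_1$ as the initial time. On $[0,t_1]$, the function $\bar\delta$ is continuous and positive. ∎

## 5. Proofs of Theorems 2, 3 and 4

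### Proof of Theorem 2

If $\overline{\mathcal D}$ is compact, the energy

$$\sum_\pm\int_{\Omega^\pm(t)}\rho^\pm\big(\tfrac12|u^\pm|^2+U\big)\,dx+\sigma|\Gamma(t)|$$

is conserved. Indeed, the derivative of the sum is $-\int_\Gamma(p^+-p^-)V=-\sigma\int_\Gamma HV=-\sigma\frac{d}{dt}|\Gamma|$. Since $U$ is bounded, $\|u^\pm(t)\|_{L^2}\le C$.

In case (a), the vorticity remains zero. In case (c), the scalar vorticity is transported and so remains bounded.

In case (d), $\operatorname{curl}u^\pm=\omega^\pm_\theta e_\theta$ is tangent to the axisymmetric interface. If $\varrho$ denotes the distance to the axis, then $\omega_\theta^\pm/\varrho$ is transported. It is bounded initially, because $|\omega_\theta^\pm|/\varrho\le|\nabla\operatorname{curl}u^\pm|$. As $\mathcal D$ is bounded, the vorticity remains bounded.

Thus $\mu=0$ and $N\le C$ in cases (a), (c) and (d).

In case (b), the components of $u^\pm$ are harmonic and square integrable. They tend to zero at infinity by the mean value property. The maximum principle gives $|u^\pm|\le L(t)$ in $\Omega^\pm(t)$. Hence $\mu=0$ and $N\le CL\le Ce^{Ct}$.

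In all four cases, (3) gives the stated bound.

For a general three-dimensional flow, (4) and the energy bound give $\int_0^T(\mu+N)<\infty$, so Theorem 1 applies. The last assertion follows from the transport of $d\beta$ in (15). ∎

### Proof of Theorem 3

Compactness gives (H1), and $V$ is smooth on $[0,T]\times M$. We verify (H2).

Fix $a\in M$. Choose coordinates centered at $x=X(T,a)$ in which the tangent plane of this sheet is horizontal. At most one other sheet passes through $x$. If there is one, it is tangent to the first, since a transversal intersection would persist for $t<T$ close to $T$.

Consider the cylinder $\mathcal C=B_\varepsilon\times(-\varepsilon,\varepsilon)$. For small $\varepsilon$ and all $t$ sufficiently close to $T$, the set $\Sigma(t)\cap\mathcal C$ consists of the graph of a function $f_t$, parametrized by points near $a$, and at most one other graph. Both graphs lie in $\{|z|<\varepsilon/4\}$.

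For $t<T$ the graphs are disjoint. So one of the regions $\mathcal C\cap\{z>f_t\}$ and $\mathcal C\cap\{z<f_t\}$ misses $\Sigma(t)$, and is filled by a single fluid. This region is simply connected, so the velocity there is $\nabla\phi$ with $\phi$ harmonic. The Neumann data of $\phi$ on the graph of $f_t$ are $\pm V$.

We apply the standard local boundary estimate for the Neumann problem. It bounds the $C^2$ norm of $\nabla\phi$ on the part of the region in $\frac12\mathcal C$ in terms of $\varepsilon$, $\|\nabla\phi\|_{L^2}$, and finitely many derivatives of $f_t$ and $V$. All these quantities are controlled uniformly as $t\to T$.

Hence (H2) holds near $(T,a)$ with some constant. By compactness, it holds on $[0,T)\times M$ with a single constant $K$.

Theorem 2 now gives $|x-x'|\ge\min\{c_T,\frac12\operatorname{dist}_\Sigma(x,x')\}$ on $\Sigma(t)$ for all $t<T$, with $c_T>0$. The induced metrics converge to a nondegenerate metric as $t\to T$. So $X(T,\cdot)$ is injective, and its image misses the wall. ∎

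### Proof of Theorem 4

In the cases considered, $\mu=0$ and $N\le CL$. By (20), it suffices to prove $L\le C$. We will show that

$$|u^-|\le C+C\sqrt{L(t)}\quad\text{on }\Gamma(t).\tag{21}$$

Since $L$ is nondecreasing and $|u^+|\le K$, this gives $L\le C+C\sqrt L$, and hence $L\le C$.

We use the notation of Section 3 with $u=u^-$ and $v=u^+$. Every point is now good. We work on one component of $M$.

*The case $n=2$.* The component is a closed curve of length between $\ell$ and $2K$. Let $b=\beta(\tau)$, where $\tau$ is its unit tangent. By (15), the circulation $\oint b\,ds$ is constant in time, so the mean of $b$ is bounded.

Proposition 6 gives $\partial_sb\le C\sqrt L$. On a closed curve of length at most $2K$, this implies $\max b-\min b\le C\sqrt L$. Since $|u|\le|b|+|V|$, we obtain (21).

*The case $n\ge3$.* The forms $\alpha$ and $\beta$ are closed, so $\nabla\alpha$ and $\nabla w$ are symmetric. Equation (14) becomes

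$$\partial_t\xi=d\big(\Pi-\tfrac12|w|^2\big).$$

By (16) and the diameter bound, we may subtract a function of time from $\Pi$ so that $|\Pi|\le C$. Since $\xi(0)$ is exact, there is a function $\psi$ with

$$d\psi=\xi,\qquad\partial_t\psi=\Pi-\tfrac12|w|^2,\qquad w=d\psi+(\kappa-1)\alpha.$$

At a minimum point of $\psi(t,\cdot)$ we have $|w|\le C$. Hence $\frac d{dt}\min\psi\ge-C$ almost everywhere.

Let $t\ge1$, and let $a$ be any point of the component. Join a minimum point of $\psi(t-1,\cdot)$ to $a$ by a constant-speed minimizing geodesic $\gamma:[t-1,t]\to M$ of the metric $g(t-1)$. Since $|\dot g|\le C$, its speed with respect to $g(s)$ is bounded. Therefore

$$\frac d{ds}\psi(s,\gamma(s))=\Pi-\tfrac12|w|^2+w(\gamma')+(1-\kappa)\alpha(\gamma')\le C.$$

It follows that

$$\psi(t,a)\le\min\psi(t-1,\cdot)+C\le\min\psi(t,\cdot)+C.$$

So the oscillation of $\psi(t,\cdot)$ is bounded uniformly for $t\ge1$.

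By Proposition 6 and (16), $\nabla^2\psi\le C_1L\,g$ for a constant $C_1$. Follow the unit-speed geodesic of $g(t)$ that starts at $a$ in the direction of $-\nabla\psi$. For all $s\ge0$ we get

$$-\operatorname{osc}\psi\le-s|\xi(t,a)|+\tfrac12C_1Ls^2.$$

Taking $s=|\xi(t,a)|/(C_1L)$ gives $|\xi(t,a)|^2\le CL$. This proves (21) for $t\ge1$. For $t\le1$, it follows from $L(t)\le Ce^{Ct}$. ∎
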